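# R-equivalence on cubic hypersurfaces: Manin's loop is a group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Manin's Moufang loop of R-equivalence classes on a smooth cubic hypersurface over an infinite field is always associative. For a cubic surface in characteristic zero, we show that the map from this loop to the Chow group of zero-cycles of degree zero has kernel and cokernel killed by 2. For diagonal cubic surfaces the map is bijective. Hence R-equivalence on a diagonal cubic surface is finite over number fields and equals Brauer equivalence over $p$-adic fields.

## 1. Introduction

Let $X$ be a smooth cubic hypersurface of dimension at least 2 over an infinite field $k$, with $X(k)\neq\emptyset$. Two rational points are *R-equivalent* if they are joined by a chain of $k$-morphisms $\mathbb P^1\to X$. Put $Q(X)=X(k)/R$.

Taking the third intersection point of a line with $X$ defines an operation $\circ$ on $Q(X)$. For any origin $o$, the law
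$$x+y=o\circ(x\circ y)$$
makes $Q(X)$ a commutative Moufang loop [Ma]. There is a homomorphism
$$\alpha:Q(X)\to A_0(X),\qquad x\mapsto x-o,$$
where $A_0(X)\subset CH_0(X)$ is the subgroup of classes of degree zero.

Three questions go back to the work of Manin and of Colliot-Thélène and Sansuc. Is $Q(X)$ a group? For surfaces, is $\alpha$ injective? Is $Q(X)$ finite over a number field?

### Previous results

* Manin showed that $Q(X)$ is the product of an abelian group killed by 2 and a loop killed by 3. He asked whether loops of point classes can be non-associative [Ma, Problem 11.11]. Kanevsky [Ka] found a non-associative example on a 3-adic diagonal cubic surface, for an equivalence relation defined by congruences. To my knowledge the question for R-equivalence has remained open.
* For surfaces, injectivity of $\alpha$ would follow from the conjectured rationality of universal torsors with a rational point [CTS]. Torsor methods apply to conic bundles of degree 4 [CTSk] and, recently, to quartic del Pezzo surfaces [UT]. These results do not cover minimal cubic surfaces.
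* Kanevsky, Salazar and Harvey [KSH] proved that $Q(X)$ is killed by 2 for a class of 2-adic surfaces with good reduction. They deduced that it is trivial for $x^3+y^3+z^3+\zeta_3w^3=0$ over $\mathbb Q_2(\zeta_3)$. Their paper surveys earlier work over local fields.
* On a cubic surface with a rational point in characteristic zero, Colliot-Thélène [CT2] proved that $CH_0$ is generated by points of degrees 1 and 3, and that every class of degree at least 10 is effective. See [Vo] for refinements, and [AS] for the proof that a zero-cycle of degree one forces a rational point.

### New results

**Theorem A.** *Let $X$ be a smooth cubic hypersurface of dimension at least 2 with a rational point, over any infinite field. Then $Q(X)$ is an abelian group.*

**Theorem B.** *Let $X$ be a smooth cubic surface with a rational point over a field of characteristic zero.*

1. *If $x,y\in X(k)$ are rationally equivalent, then $x\circ x=y\circ y$ in $Q(X)$.*
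2. *The kernel and cokernel of $\alpha$ are killed by 2. In particular, $\alpha$ is an isomorphism on 3-primary parts.*

**Theorem C.** *Let $X$ be a smooth diagonal cubic surface $\sum_{i=1}^4a_ix_i^3=0$ with a rational point over a field $k$ of characteristic zero. Then $\alpha$ is an isomorphism. Consequently:*

1. *$X(k)/R$ is finite if $k$ is a number field or, more generally, is finitely generated over $\mathbb Q$;*
2. *R-equivalence equals Brauer equivalence if $k$ is $p$-adic, for every $p$ and every reduction type.*

These rest on a statement about the Hilbert schemes $X^{[n]}$ of subschemes of length $n$.

**Theorem D.** *Let $X$ be as in Theorem B and let $n\ge3$. The cycle class map is a bijection from $X^{[n]}(k)/R$ to the set of classes of degree $n$ in $CH_0(X)$. In particular, every class of degree at least 3 is effective.*

In §7 we deduce that smooth cubic threefolds over fields of characteristic zero and cohomological dimension one have at most one R-equivalence class. In §8 we show that the bound 3 in Theorem D is optimal and that $\alpha$ need not be surjective.

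For a general cubic surface I do not prove that $\alpha$ is injective on 2-torsion. Thus, for a general cubic surface over a number field, finiteness is obtained only for the 3-primary part of $Q(X)$.

### Method

The method resembles the global idea in Tian's proof of weak approximation for cubic hypersurfaces [Ti]. He trades a point for a residual point of degree two, using a rational space of choices. He solves the problem there and returns by taking the third point on a line.

We make similar trades for R-equivalence, and continue to points of large degree, where R-equivalence becomes rational equivalence. The linear systems used are those of Coray [Co] and Colliot-Thélène [CT2]. Every step is reversible except the one between degrees 2 and 3. We cross that step with curves of genus two, at the cost of a factor 2, and compute the result by degenerating to two elliptic curves. The example in §8 uses Tian's other tool, a ramified base change.

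## 2. Preliminaries

The characteristic is zero unless stated otherwise.

### 2.1. Known facts about cubics

Three points are *collinear* if they form the intersection cycle of $X$ with a line, or lie on a line contained in $X$.

**(M1)** Over any infinite field, $X$ is unirational [Ko1], and the R-classes of two members of a collinear triple determine the class of the third [Ma, Theorem 14.3]. This defines $\circ$. It is commutative and satisfies $x\circ(x\circ y)=y$.

**(M2)** As a loop, $Q(X)=Q_2\times Q_3$, where $Q_2$ is an abelian group killed by 2 and $Q_3$ is a loop killed by 3 [Ma, Corollary 13.3].

**(M3)** Over any infinite field, each R-class contains $f(U(k))$ for some dominant morphism $f:U\to X$ with $U$ open in an affine space. In particular each class is Zariski dense.

Indeed, unirationality gives (M3) for one class. Composing with the birational involutions $y\mapsto z\circ y$, for $z\in X(k)$, gives it for all classes.

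**(M4)** Let $X$ be a smooth projective geometrically rational surface with a rational point. Then $A_0(X)$ is finite if $k$ is finitely generated over $\mathbb Q$. It is zero if $\operatorname{cd}k\le1$. It injects into $\operatorname{Hom}(\operatorname{Br}X,\mathbb Q/\mathbb Z)$ if $k$ is $p$-adic. See [Bl, CT1].

### 2.2. Rational maps and R-equivalence

Consider the category of smooth $k$-varieties with birational morphisms inverted. The main theorem of Kahn and Sujatha [KS] says that, in this category,
$$\operatorname{Hom}(U,Y)=Y(k(U))/R\qquad\text{for $Y$ proper.}$$
Put $R(U)=\operatorname{Hom}(\operatorname{Spec}k,U)$, so that $R(Y)=Y(k)/R$ for proper $Y$. Every rational map $f$ of smooth varieties induces a map $f_*$ on these sets, with the following properties. Disconnected varieties are treated componentwise.

**(F1)** If $f$ is defined at a rational point $y$, then $f_*[y]=[f(y)]$. If the image of $f$ meets the domain of $g$, then $(gf)_*=g_*f_*$.

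**(F2)** Birational maps and projections of projectivized vector bundles induce bijections.

**(F3)** If $Y$ is proper and $f,g:U\dashrightarrow Y$ are R-equivalent as points of $Y(k(U))$, then $f_*=g_*$.

**(F4)** Let $f:Y\dashrightarrow Y'$ be a rational map of smooth projective varieties. Let $y(t)\in Y(k[[t]])$ have its generic point in the domain of $f$, and let $y'(t)\in Y'(k[[t]])$ extend its image. Then $f_*[y(0)]=[y'(0)]$.

To see (F4), resolve the indeterminacy of $f$ without changing its domain, lift the arc by properness, and apply (F1). Note that every rational point of $Y$ is the origin of an arc whose generic point lies in a prescribed dense open set.

For smooth projective varieties we also have $R(Y\times Y')=R(Y)\times R(Y')$. Composing with the projections shows that $(f\times g)_*=f_*\times g_*$.

## 3. Hilbert schemes: proof of Theorem D

In §§3–4, $X$ is a smooth cubic surface with a rational point $o$, and $H$ is its hyperplane class. Each $X^{[n]}$ is smooth, projective and geometrically integral. Put
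$$M_n=R(X^{[n]}),\qquad M=\coprod_{n\ge0}M_n.$$
Disjoint union defines dominant rational maps $X^{[m]}\times X^{[n]}\dashrightarrow X^{[m+n]}$. By (F1), they make $M$ a commutative graded monoid, which we write multiplicatively.

The cycle class defines a map $\operatorname{cl}:M\to CH_0(X)$. It is a monoid homomorphism by (F4), because the cycle of a flat limit of disjoint unions is the sum of the limit cycles.

A closed point $P$, with its reduced structure, has a class $[P]\in M_{\deg P}$. For an effective zero-cycle $z=\sum m_PP$, put
$$\langle z\rangle=\prod_P[P]^{m_P}\in M.$$

### 3.1. Divisors on curves

**Lemma 3.1.** *Let $\Gamma$ be a smooth projective integral curve, and let $\nu:\Gamma\to X$ be birational onto its image. Let $\nu_n:\operatorname{Sym}^n\Gamma\dashrightarrow X^{[n]}$ be the induced rational map. For every effective divisor $D$ of degree $n$ on $\Gamma$,*
$$(\nu_n)_*[D]=\langle\nu_*D\rangle .$$

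*Proof.* The maps $\nu_n$ commute with addition on dense open sets. By (F1), the left side is therefore multiplicative in $D$. So we may assume that $D=P$ is a closed point. Let $L=k(P)$ and $d=[L:k]$.

There is a rational map from the Weil restriction
$$N:\operatorname{Res}_{L/k}X_L\dashrightarrow X^{[d]},$$
which geometrically sends $d$ distinct points to their union. The two composites
$$\operatorname{Res}_{L/k}\Gamma_L\to\operatorname{Res}_{L/k}X_L\dashrightarrow X^{[d]},\qquad
\operatorname{Res}_{L/k}\Gamma_L\to\operatorname{Sym}^d\Gamma\dashrightarrow X^{[d]}$$
are defined and agree on a dense open set. Hence, for every $\gamma\in\Gamma(L)$,
$$N_*[\nu\gamma]=(\nu_d)_*[\gamma_*(\operatorname{Spec}L)].\tag{1}$$
Take for $\gamma$ the tautological point at $P$, and put $x=\nu\gamma\in X(L)$. We get $(\nu_d)_*[P]=N_*[x]$.

Now let $P'=\nu(P)$ and $m=[L:k(P')]$. By Bertini, there is a smooth curve $\iota:C\hookrightarrow X$ through $P'$. Apply (1) to $\iota$ and $x\in C(L)$, and use multiplicativity for $\iota$:
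$$N_*[x]=(\iota_d)_*[mP']=[P']^m=\langle\nu_*P\rangle.\qquad\square$$

**Corollary 3.2.**

1. *If $D,D'$ are linearly equivalent effective divisors on $\Gamma$, then $\langle\nu_*D\rangle=\langle\nu_*D'\rangle$.*
2. *If $Z\in X^{[3]}(k)$ has underlying cycle $z$, then $[Z]=\langle z\rangle$.*

*Proof.* (1) A pencil joins $D$ to $D'$ in the symmetric power of $\Gamma$.

(2) A curvilinear $Z$ lies on a smooth curve in $X$, by Bertini, and the lemma applies. The only other possibility is $Z=V(\mathfrak m_x^2)$ with $x\in X(k)$. Let $u,v$ be local parameters at $x$. The ideals
$$(u^2-tv,\ uv,\ v^2)+\mathfrak m_x^3$$
define a flat family over $\mathbb A^1$. It joins $Z$ to a curvilinear scheme with the same cycle. $\square$

### 3.2. Adding a point

**Proposition 3.3.** *For $p\in X(k)$ and $n\ge3$, multiplication by $[p]$ is a bijection $M_n\to M_{n+1}$.*

*Proof.* **Choice of a linear system.** For $a\in\{0,1,2\}$, let $Y$ be the blow-up of $X$ at $a$ general rational points. It is a del Pezzo surface of degree $3-a$. For $m\ge2$, the divisor
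$$D=(m-2)H-2K_Y$$
is ample and base point free. Put $g_m=1+3m(m-1)/2$. By adjunction, Riemann–Roch and Kodaira vanishing, the genus $g$ and the dimension $r$ of $|D|$ are
$$g=g_m-a,\qquad r=g_{m+1}-1-3a.$$
We can choose $(m,a)$ so that
$$g\le n\le r-2.\tag{2}$$
Indeed:

* $(2,1)$ works for $n=3$.
* $(m,0)$ works for $g_m\le n\le g_{m+1}-3$. Note that $g_2=4$.
* For $m\ge3$, the pair $(m,2)$ works for $n=g_m-2$ and $n=g_m-1$, because $g_{m+1}-9\ge g_m$.

By (F2), we may replace $X^{[j]}$ by $Y^{[j]}$. By (M3), we may move $p$ in its class so that it avoids the blown-up points and lies on a smooth member of $|D|$.

**Curves through a subscheme.** Put $W=H^0(Y,\mathcal I_p(D))$, which has dimension $r$. Let $B$ be the nonempty open set of smooth curves in this linear system. These curves are geometrically connected, since $D$ is ample. For $j=n,n+1$, let
$$A_j=\{(C,Z):C\in B,\ Z\in\operatorname{Sym}^jC\}.$$
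This is a smooth integral variety.

The restriction of $W$ to a curve $C\in B$ has dimension $r-1\ge n+1$. So $j$ general points of $C$ impose independent conditions on $W$. Over the open subset of $Y^{[j]}$ where the conditions are independent, the members of the linear system that contain the subscheme form a projectivized vector bundle. This bundle and $A_j$ have a nonempty open set in common. By (F2), the map $A_j\to Y^{[j]}$ induces a bijection on $R(-)$.

**Comparison.** Consider
$$I=\{(C,Z,Z')\in A_n\times_BA_{n+1}:\ Z+p\sim Z'\text{ on }C,\ \ H^1(C,\mathcal O(Z))=0\}.$$
It is nonempty because $n\ge g$. By cohomology and base change, it is a projectivized vector bundle over an open subset of $A_n$, with fibres $|Z+p|$. It is also one over an open subset of $A_{n+1}$, with fibres $|Z'-p|$ of dimension $n-g\ge0$. Therefore the projections
$$\rho:I\to Y^{[n]},\qquad \rho':I\to Y^{[n+1]}$$
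both induce bijections on $R(-)$.

Let $s:Y^{[n]}\dashrightarrow Y^{[n+1]}$ be the map $Z\mapsto Z\cup\{p\}$. Over $k(I)$, a pencil on $C$ joins $Z+p$ to $Z'$. By (F3), $s_*\rho_*=\rho'_*$. Hence $s_*$, which is multiplication by $[p]$, is bijective. $\square$

### 3.3. Proof of Theorem D

Let $G$ be the graded monoid obtained from $M$ by inverting $[o]$. By Proposition 3.3, $M_n\to G_n$ is bijective for $n\ge3$. The homomorphism $\operatorname{cl}$ extends to $G$.

The class of every closed point $P$ is invertible in $G$. To see this, take a smooth geometrically connected curve in $X$ through $P$ and $o$. For large $N$, Riemann–Roch gives a linear equivalence $No\sim P+E$ on it with $E$ effective. By Corollary 3.2(1), $[P]\langle E\rangle=[o]^N$.

Thus $\langle-\rangle$ extends to a homomorphism from the group of all zero-cycles to $G^\times$. By Corollary 3.2(1), it factors through a degree-preserving homomorphism
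$$\psi:CH_0(X)\to G^\times.$$
By construction, $\operatorname{cl}\circ\psi$ is the identity. By Corollary 3.2(2), $\psi\circ\operatorname{cl}$ is the identity on $M_3=G_3$. This proves the theorem for $n=3$. Proposition 3.3 then gives it for all $n\ge3$. $\square$

## 4. Returning from three points to one

**Proposition 4.1.** *There are a rational map $\varphi:X^{[3]}\dashrightarrow X$, points $a,b,c,e\in X(k)$ and a class $z_0\in CH_0(X)$ such that*
$$\varphi_*([x][a][b])=c\circ\bigl(e\circ(x\circ x)\bigr)\quad\text{in }Q(X),\qquad x\in X(k),\tag{3}$$
$$\operatorname{cl}(\varphi_*\xi)=z_0-2\operatorname{cl}(\xi),\qquad \xi\in M_3.\tag{4}$$

*Proof.* Let $Y$ be the del Pezzo surface of degree one obtained by blowing up two general rational points of $X$. Let $e$ be the base point of the pencil $|-K_Y|$. We also write $e$ for its image in $X$. Let $Y^\circ$ be the complement of $e$ and of the two exceptional curves, viewed also as an open subset of $X$.

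Two distinct members of $|-K_Y|$ meet only at $e$, and do so transversally. A smooth member maps isomorphically onto a plane section of $X$. We give it the group law $\oplus$ with origin $e$. For $m\ne0$, multiplication by $m$ on these curves is a dominant rational self-map of $Y$.

**Step 1: a map to $Y^{[2]}$.** The system $|-2K_Y|$ is base point free of dimension 3. Its smooth members $D$ have genus 2, and $-K_Y\cdot D=2$.

Let $U\subset Y^{[3]}$ be the open set of subschemes $Z$ with the following properties:

* $Z$ lies on a unique $D\in|-2K_Y|$, and this curve is smooth;
* the line bundle $\mathcal O_D(2Z)\otimes\mathcal O_Y(2K_Y)|_D$, which has degree 2, has $h^0=1$.

Taking the divisor of a nonzero section defines a morphism
$$\delta:U\to Y^{[2]}.$$
Step 2 will show in particular that $U$ is nonempty.

**Step 2: degeneration.** Choose a general point $a\in Y(k)$, and let $C_2$ be the smooth anticanonical curve through it. Put
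$$b=a\oplus a,\qquad c=a\oplus a\oplus b\oplus b.$$
By generality, $a,b,c\in Y^\circ$ and $a\ne b$. We now fix these points.

Let $x\in Y^\circ(k)$ be general in its R-class. Then the anticanonical curve $C_1$ through $x$ is smooth and differs from $C_2$. Moreover $x'=x\oplus x$ lies in $Y^\circ$ and on no line of $X$. We claim that
$$\delta_*[\{x,a,b\}]=[\{x',c\}].\tag{5}$$

First, $D_0=C_1+C_2$ is the only member of $|-2K_Y|$ through $x,a,b$. A member through $a,b$ that does not contain $C_2$ would give $a+b\sim2e$ on $C_2$, and hence $c=e$. So any such member contains $C_2$, and the residual anticanonical curve through $x$ is $C_1$.

Let $s_i$ be an equation of $C_i$. Choose $w\in H^0(Y,-2K_Y)$ with smooth zero locus and $w(e)\neq0$. Set
$$\mathcal D=\{s_1s_2=tw\}\subset Y\times\operatorname{Spec}k[[t]].$$
This family is flat, with smooth generic fibre and special fibre $D_0$. The total space is regular, because $w(e)\neq0$. So $C_2$ is a Cartier divisor on $\mathcal D$. Since $C_1+C_2$ is principal,
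$$\mathcal O_{\mathcal D}(C_2)|_{C_1}=\mathcal O_{C_1}(e),\qquad
\mathcal O_{\mathcal D}(C_2)|_{C_2}=\mathcal O_{C_2}(-e).$$

By Hensel's lemma, $x,a,b$ lift to disjoint sections $\tilde x,\tilde a,\tilde b$ of $\mathcal D$. Put
$$\mathcal L=\mathcal O_{\mathcal D}(2\tilde x+2\tilde a+2\tilde b+C_2)\otimes\mathcal O_Y(2K_Y)|_{\mathcal D}.$$
As $K_Y|_{C_i}\sim-e$, we find
$$\mathcal L|_{C_1}=\mathcal O(2x-e)=\mathcal O(x'),\qquad
\mathcal L|_{C_2}=\mathcal O(2a+2b-3e)=\mathcal O(c).$$
Each restriction has $h^0=1$ and $h^1=0$, and its nonzero sections do not vanish at $e$. The exact sequence
$$0\to\mathcal L|_{D_0}\to\mathcal L|_{C_1}\oplus\mathcal L|_{C_2}\to\mathcal L|_e\to0$$
therefore gives $h^0(\mathcal L|_{D_0})=1$ and $h^1(\mathcal L|_{D_0})=0$. A nonzero section of $\mathcal L|_{D_0}$ has divisor $x'+c$.

By cohomology and base change, this section lifts to $\mathcal D$, and $h^0=1$ on the generic fibre. The zero scheme of the lift is finite and flat of degree 2 over $k[[t]]$, with special fibre $\{x',c\}$.

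By semicontinuity, the generic fibre of $\tilde x\cup\tilde a\cup\tilde b$ lies on a unique member of $|-2K_Y|$. It thus belongs to $U$, and its image under $\delta$ is the generic fibre of the zero scheme just constructed. Now (F4) gives (5).

**Step 3: the third point.** Let $\tau:Y^{[2]}\dashrightarrow X$ send a pair to the third point of $X$ on the line that it spans. This map is defined at $\{x',c\}$, which lies in the closure of the image of $\delta$. So $\tau\delta$ is a rational map, and we regard it as a map $\varphi:X^{[3]}\dashrightarrow X$.

By (5), $\varphi_*([x][a][b])=c\circ x'$. The chord and tangent construction on $C_1$ gives $x'=e\circ(x\circ x)$. This proves (3), since both sides depend only on the R-class of $x$.

Let $h\in CH_0(X)$ be the class of a line section. In $CH_0(Y)$ we have $(2K_Y)\cdot(-2K_Y)=-4e$. Hence there is a dense open subset of $X^{[3]}$ whose points $Z$, over any extension $F$ of $k$, satisfy
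$$\operatorname{cl}\varphi(Z)=h+4e-2\operatorname{cl}Z\quad\text{in }CH_0(X_F).$$
Given any rational point of $X^{[3]}$, choose an arc through it with generic point in this open set. Apply (F4) and the specialization homomorphism $CH_0(X_{k((t))})\to CH_0(X)$ of [Fu, §20.3]. This gives (4) with $z_0=h+4e$. $\square$

## 5. Proofs of Theorems B and A

### Proof of Theorem B

Suppose that $x$ and $y$ are rationally equivalent. By Theorem D, $[x][a][b]=[y][a][b]$ in $M_3$. Apply (3). The maps $c\circ-$ and $e\circ-$ are involutions of $Q(X)$, so $x\circ x=y\circ y$. This proves (1).

If $\alpha(x)=0$, then (1) gives
$$2x=o\circ(x\circ x)=o\circ(o\circ o)=o.$$
So the kernel of $\alpha$ is killed by 2.

By Theorem D, $\operatorname{cl}(\xi)$ runs through all classes of degree 3 as $\xi$ runs through $M_3$. By (4), the image of $\alpha$ contains a coset of $2A_0(X)$. The image is a subgroup, so it contains $2A_0(X)$. With (M2), it follows that $\alpha$ maps $Q_3$ isomorphically onto the 3-primary part of $A_0(X)$. $\square$

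### Proof of Theorem A

**Surfaces in characteristic zero.** By Theorem B, $Q_3$ embeds in an abelian group. By (M2), $Q(X)$ is an abelian group, for any choice of origin. In other words,
$$o\circ\bigl((o\circ(x\circ y))\circ z\bigr)=o\circ\bigl(x\circ(o\circ(y\circ z))\bigr)\tag{6}$$
for all classes $o,x,y,z$.

**Higher dimension in characteristic zero.** By (M3) and Bertini, any four classes have representatives spanning a $\mathbb P^3$ that cuts out a smooth cubic surface $S\subset X$. The map $Q(S)\to Q(X)$ preserves $\circ$. So (6) holds in $Q(X)$.

**Positive characteristic.** Let $\mathcal O$ be a complete discrete valuation ring with residue field $k$ and fraction field $K$ of characteristic zero. Lift $X$ to a smooth cubic hypersurface over $\mathcal O$.

Each pair of points composed in (6) is given by a dominant rational map $X^4\dashrightarrow X^2$. By (M3), we can therefore choose representatives $o,x,y,z$ so that each such pair consists of distinct points spanning a line not contained in $X$. Lift the four points by Hensel's lemma. All compositions in (6) are then defined over $\mathcal O$ and commute with reduction.

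The two resulting $K$-points are R-equivalent, by the case of characteristic zero. So are their reductions, because R-equivalence specializes (cf. [Ko2]). Indeed, a morphism from $\mathbb P^1_K$ extends to a surface obtained from $\mathbb P^1_{\mathcal O}$ by repeatedly blowing up closed points. Any two $k$-points of its special fibre are joined by a chain of copies of $\mathbb P^1_k$. $\square$

## 6. Diagonal surfaces: proof of Theorem C

Put $\kappa=o\circ o$. In the group $Q=Q(X)$ we have $u+(o\circ u)=\kappa$ for every $u$. Hence
$$x\circ y=\kappa-x-y.\tag{7}$$
By (M2) and (7), the following are equivalent: $Q_2=0$; $Q=2Q$; the map $x\mapsto x\circ x$ is surjective.

**Lemma 6.1.** *If $X$ is diagonal, then $Q_2=0$.*

*Proof.* **Case 1: $k$ contains a primitive cube root of unity $\omega$.** Let $V$ be the $\mathbb F_2$-vector space with generators $v_x$, for $x\in Q$, and relations
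$$v_x+v_y+v_{x\circ y}=0.$$
By (7), the assignment $v_x\mapsto x+\kappa$ defines a surjection $V\to Q/2Q$. So it suffices to show that $V=0$.

Linear automorphisms of $X$ act on $V$. For $i=1,2,3$, let $\sigma_i$ multiply the coordinate $x_i$ by $\omega$. For nonempty $I\subset\{1,2,3\}$, put $\sigma_I=\prod_{i\in I}\sigma_i$.

Take a general point $x\in X(k)$, and multiply its coordinates indexed by $I$ by a parameter $\lambda$. This describes a line, on which the equation of $X$ becomes
$$(\lambda^3-1)\sum_{i\in I}a_ix_i^3=0.$$
So $x,\sigma_Ix,\sigma_I^2x$ are collinear. By (M3), $1+\sigma_I+\sigma_I^2=0$ on $V$.

Suppose that $V\neq0$. Then the commuting operators $\sigma_i$ have a common eigenvector in $V\otimes\mathbb F_4$, with eigenvalues $\chi_i\in\mathbb F_4^\times$. The relations force $\prod_{i\in I}\chi_i\ne1$ for every nonempty $I$. So
$$1,\quad\chi_1,\quad\chi_1\chi_2,\quad\chi_1\chi_2\chi_3$$
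are four distinct elements of a group of order 3. This is impossible.

**Case 2: $K=k(\omega)$ is quadratic over $k$.** We use Manin's norm map [Ma, §15]. Sending $y$ to the third point on the line through $y$ and its conjugate $\bar y$ defines a rational map $\operatorname{Res}_{K/k}X_K\dashrightarrow X$. It induces a map of sets
$$T:Q(X_K)\to Q(X).$$
This map is surjective. Indeed, for general $x\in X(k)$, the conjugate of $\sigma_1x$ is $\sigma_1^2x$, so $T(\sigma_1x)=x$.

We claim that
$$T(y\circ y)=T(y)\circ T(y).\tag{8}$$
Apply Weil restriction to the parametrization in (M3). This shows that each R-class of $X(K)$ is dense in $\operatorname{Res}_{K/k}X_K$. We may therefore assume that $y$ and $\bar y$ lie on a smooth plane section $C$ defined over $k$.

By (F1), applied to $\operatorname{Res}_{K/k}C_K$, the map $T$ is given on all of $C(K)$ by $u\mapsto u\circ\bar u$, computed on $C$. Both sides of (8) are thus represented by the point of $C$ linearly equivalent to $2y+2\bar y-H|_C$. This proves (8).

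By Case 1, $y\mapsto y\circ y$ is surjective on $Q(X_K)$. By (8) and the surjectivity of $T$, it is surjective on $Q(X)$. $\square$

*Proof of Theorem C.* By Lemma 6.1 and Theorem B, $\alpha$ is injective and its cokernel is killed by 2.

There is an extension $L/k$ of degree dividing 27 that contains a cube root of each $a_i/a_4$. Over $L$, the surface becomes the Fermat cubic. That surface is $L$-rational, since it contains the Galois-stable pair of skew lines
$$x_1+\omega^jx_2=x_3+\omega^jx_4=0,\qquad j=1,2.$$
So $A_0(X_L)=0$, and taking norms gives $27A_0(X)=0$. Hence the cokernel of $\alpha$ vanishes. Assertions (1) and (2) now follow from (M4). $\square$

## 7. Fields of cohomological dimension one

**Corollary 7.1.** *Let $k$ have characteristic zero and $\operatorname{cd}k\le1$, for example the function field of a complex curve. Let $X$ be a smooth cubic hypersurface of dimension $d\ge3$, or a smooth diagonal cubic surface. Then any two points of $X(k)$ are R-equivalent.*

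Over $C_1$ fields, the range $d\ge4$ follows from Madore's method of intersecting tangent sections [Mad].

*Proof.* For diagonal surfaces, use Theorem C and (M4).

Let $d\ge3$. Any two classes $x,y$ have representatives on a smooth surface section $S$, and $A_0(S)=0$ by (M4). Theorem B gives $x\circ x=y\circ y$. It remains to prove that $x\circ x=x$ for every class.

Take a general representative $x$. In suitable coordinates, $x=(1:0:\dots:0)$ and its tangent hyperplane section is
$$x_0q(u)+c(u)=0,\qquad u=(u_1,\dots,u_d).$$
The Gauss map of $X$ is finite, and hence generically unramified. So $q$ is nondegenerate and the section has isolated singularities. As $d\ge3$, the section is irreducible, so $q$ does not divide $c$.

Since $\operatorname{cd}k\le1$, the quadric $q=0$ has a rational point, and so a dense set of them. Consider the rational map
$$\mathbb P^{d-1}\dashrightarrow X,\qquad u\mapsto(-c(u):q(u)u).$$
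Where $q(u)\neq0$, its values lie in the class $x\circ x$. At a rational point with $q(u)=0\neq c(u)$, its value is $x$. Therefore $x\circ x=x$. $\square$

## 8. Sharpness

**Proposition 8.1.** *Let $k=\mathbb R((t))$ and $f(x,w)=(x+3w)(x^2+w^2/4)$. The cubic surface*
$$X:\quad ty^3+t^2z^3-3tyzw+f(x,w)=0$$
*is smooth and has a rational point, but $CH_0(X)$ is not generated by rational points. The map $\alpha$ is not surjective, and some class of degree 2 is not effective.*

*Proof.* The point $p$ given by $y=z=x+3w=0$ is rational. Let $L=\mathbb R((s))$ with $s^3=t$. The substitution $u=sy$, $v=s^2z$ identifies $X_L$ with the base change of the real surface
$$X_0:\quad u^3+v^3-3uvw+f(x,w)=0.$$

**Smoothness.** The section $w=0$ of $X_0$ is smooth. On the chart $w=1$, write the equation as $F(u,v)+f(x)=0$. The critical values of $F=u^3+v^3-3uv$ are $0$ and $-1$. The polynomial $f$ has simple roots. So does $f-1$, since its signs at $-3,-1,0,1$ alternate. Hence $X_0$ and $X$ are smooth.

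**A real component.** Let $B$ be the part of $X_0(\mathbb R)$ in the region
$$w=1,\qquad |x|\le1,\qquad u,v\ge0.$$
On the quadrant $u,v\ge0$, the function $F$ is proper and at least $-1$, and it is nonnegative on the boundary. Also $f>0$ on $[-1,1]$, and $f(\pm1)>1$. So $B$ is compact and avoids the boundary of the region. It is therefore open and closed in $X_0(\mathbb R)$. It is nonempty, because $F(1,1)=-1$ and $f(0)<1<f(1)$.

Counting real points in $B$ modulo 2 defines a homomorphism $CH_0(X_0)\to\mathbb Z/2$. This is well defined because a rational function on a real curve changes sign an even number of times on each circle. Composing with base change and specialization, we get
$$\theta:CH_0(X)\to CH_0(X_L)\to CH_0(X_0)\to\mathbb Z/2.$$

**Rational points.** For a point of $X(k)$, the nonzero coordinates in the three groups $(x,w)$, $u$, $v$ have $s$-adic valuations congruent to $0,1,2$ modulo 3, respectively. So only one group survives in the reduction. The points where only $u$ or only $v$ is nonzero do not lie on $X_0$. The reduction is thus the unique real point with $u=v=0$, which has $x/w=-3$ and is not in $B$. Hence $\theta$ vanishes on all rational points.

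**A cubic point.** A point $b\in B$, viewed in $X_0(L)=X(L)$, is therefore not defined over $k$. It gives a closed point $P\in X$ of degree 3. The cycle $P_L$ is the sum of $b$ and a point with residue field $\mathbb C((s))$. The latter specializes to a norm from $\mathbb C$ and contributes zero. So $\theta(P)=1$, and $P-3o$ is not in the image of $\alpha$.

Finally, the class of a line section is a sum of three rational points. By the secant construction, every effective cycle of degree 2 then lies in the subgroup generated by rational points. So the class of $P-p$ is not effective. $\square$
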